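\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\der}{\,\mathrm{d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sc}{\mathcal{S}}

\title{Non-uniqueness of mass-conserving solutions of the coagulation equation with smooth homogeneous kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the initial value problem for Smoluchowski's equation with a smooth kernel of homogeneity $\gamma<1$. Under natural bounds on the kernel, solutions are known to be unique if the datum has a finite moment of order $\gamma$. We prove that finite mass is not enough, and neither is any moment of order larger than $\gamma$. For every $\gamma<\rho<1$ there are a positive analytic kernel and a smooth datum with bounded support, of size $x^{-1-\rho}$ at the origin, with a continuum of mass-conserving solutions. For $\gamma=0$ the kernel is a rational function which lies between two positive constants. We also prove that such a kernel has to depend on $\rho$.
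\end{abstract}

\tableofcontents

\section{Introduction}

The kernels used in applications of Smoluchowski's coagulation equation
\begin{equation}\label{smol}
\partial_t f(t,x)=\frac12\int_0^xK(x-y,y)f(t,x-y)f(t,y)\der y-f(t,x)\int_0^\infty K(x,y)f(t,y)\der y
\end{equation}
are typically smooth, symmetric and homogeneous of some degree $\gamma$. Here $f(t,x)$ is the density of clusters of size $x>0$. We are interested in the non-gelling range $\gamma<1$. The natural condition on the initial datum is then that its mass $\int xf_{\rm in}\der x$ is finite. For a class of homogeneous kernels, Escobedo and Mischler \cite{EM} constructed mass-conserving solutions under this condition alone.

The uniqueness theory asks for more. Suppose that
\begin{equation}\label{FLclass}
K(x,y)+x|\partial_xK(x,y)|\le C(x+y)^\gamma .
\end{equation}
Fournier and Lauren\c{c}ot \cite{FL} proved uniqueness when $\gamma\neq0$ and $\int x^\gamma f_{\rm in}\der x<\infty$. For $\gamma=0$ the corresponding statement is the classical one for bounded kernels and a finite number of clusters, see \cite{Mel,Nor}. This moment condition restricts the datum near the origin, and it excludes solutions of interest. The self-similar solutions for the product kernel are of size $x^{-1-\gamma}$ at the origin \cite{NV11}, and those with fat tails start from $x^{-1-\rho}$ with $\gamma<\rho<1$ \cite{MP04,NV13}. For the constant kernel the condition is not needed: the transform $\int(1-e^{-sx})f\der x$ solves an ordinary differential equation \cite{MP04}, so every datum of finite mass has only one mass-conserving solution.

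This leads to the following question. \emph{For a smooth homogeneous kernel of degree $\gamma<1$, does a datum of finite mass determine the mass-conserving solution? If not, does a moment of some order $p>\gamma$ suffice?}

We show that both answers are negative, for every $\gamma<1$. In particular, the order of the moment in \cite{FL} is optimal. The kernels have the form
\begin{equation}\label{kernel}
K=K_1+\frac1\Lambda K_0 ,
\end{equation}
where $\Lambda$ is small and $K_0$ acts only on pairs whose size ratio lies in two bounded intervals. The kernel $K_1$ can be prescribed. It may be, for instance, the constant, the sum or the Brownian kernel.

The method comes from the work of Cristian and Vel\'azquez \cite{CV} on clusters with a volume and a surface area. In their model a fast transport relaxes the area before the next collision takes place. They follow this transport by means of its dual equation, with the collisions as an error term. They conclude that the slow dynamics sees the kernel only at the end point of the transport. Uniqueness is mentioned in \cite{CV} as open in general, but it is not studied there.

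Equation \eqref{smol} has neither a second variable nor a transport term. However, a few large clusters which absorb many small ones move approximately by transport, as in the Oort--Hulst--Safronov model \cite{LLW}. We use a datum with infinitely many levels $n$. Level $n$ consists of \emph{droplets} of size $Q^{-n}$ and of much rarer \emph{collectors} of size $RQ^{-n}$, where $R\gg Q\gg1$. The collectors always absorb the droplets of their own level, and this transports them to larger sizes. If they are carried past a threshold, they also absorb the droplets of level $n-1$. In that case we call level $n$ active.

Each level is much faster than the previous one. Hence, as in \cite{CV}, level $n-1$ sees only where the transport at level $n$ has led. If level $n$ is active, it removes the droplets of level $n-1$ before their own collectors can reach the threshold. If it is not, these collectors receive all their droplets and level $n-1$ becomes active. So the active levels are either the even or the odd ones, and the datum does not determine which.

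The closest earlier result is the example of Norris \cite{Nor} of two mass-conserving solutions with the same datum. The idea of an infinite chain whose even and odd truncations have different limits is his. His kernel is prescribed by hand on a sparse set of sizes, and it is neither bounded, nor homogeneous, nor positive. A single collision removes both partners from his chain. A kernel satisfying \eqref{FLclass} hardly distinguishes $x$ from $x+y$ when $y\ll x$, and a positive kernel eventually destroys every level. The fast transport overcomes both difficulties.

The construction also has a consequence for long times. For the solvable kernels, the dynamics in self-similar variables is ultimately determined by the tail of the datum \cite{MP04,MP08}. For a class of kernels close to the constant one, the tail determines the self-similar profile \cite{Thr}. For our kernels, a compactly supported change of a fat-tailed datum need never be forgotten.

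\subsection{Notations and plan of the paper}

We use the following conventions.
\begin{itemize}
\item Integrals without limits are taken over $(0,\infty)$, and $M_p(f):=\int x^pf\der x$.
\item $\chi_\varphi(x,y):=\varphi(x+y)-\varphi(x)-\varphi(y)$. If $\varphi(x)/x$ is non-increasing, then $\chi_\varphi\le0$.
\item $C$ denotes a constant which may change from line to line. Its dependence on the parameters is specified in each part of the proof.
\end{itemize}

The results are stated in Section \ref{setting}. In Section \ref{transport} we construct the kernel and the datum, derive the transport equation for the collectors and prove that the levels alternate. In Section \ref{limit} we pass to the limit in truncated problems and obtain non-uniqueness. Section \ref{weak} contains the complementary uniqueness result.

\subsection{Setting and main results}\label{setting}

We fix exponents $\gamma<1$, $\alpha\ge0$, $\beta:=\gamma+\alpha$ and $\rho$ such that
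\begin{equation}\label{exponents}
\beta<\rho<1-\alpha ,
\end{equation}
and we set $W(x,y):=\max\{x,y\}^{\beta}\min\{x,y\}^{-\alpha}$. The main case is $\alpha=0$, in which $\rho\in(\gamma,1)$ is arbitrary. We consider symmetric kernels $K_1\in C^1((0,\infty)^2)$ with
\begin{equation}\label{K1}
0\le K_1\le W,\qquad \sup_{x,y>0}\frac{x|\partial_xK_1(x,y)|}{W(x,y)}<\infty .
\end{equation}

\begin{defi}\label{solution}
Let $f_{\rm in}\ge0$ have finite mass. A function $f\geq 0$ is a \emph{mass-conserving solution} of \eqref{smol} with datum $f_{\rm in}$ if $t\mapsto xf(t,x)$ is weakly continuous from $[0,\infty)$ to $L^1(0,\infty)$, if $M_1(f(t))=M_1(f_{\rm in})$ for all $t$, and if
\begin{equation}\label{weakform}
\int\varphi f(t)\der x=\int\varphi f_{\rm in}\der x+\frac12\int_0^t\iint K\chi_\varphi f(s,x)f(s,y)\der x\der y\der s
\end{equation}
for all $t\ge0$ and $\varphi\in C^1_c(0,\infty)$, the last integral being absolutely convergent.
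\end{defi}

\subsection*{The case of fast absorption}

\begin{teo}\label{main}
Assume \eqref{exponents}. There exist a number $\Lambda_0>0$, a smooth function $F$ on $(0,\infty)$ with $0\le F\le Cx^{-1-\rho}$, and a smooth symmetric kernel $K_0\ge0$, homogeneous of degree $\gamma$ and vanishing for large size ratios, with the following property.

Let $K$ be given by \eqref{kernel}, with $K_1$ as in \eqref{K1} and $0<\Lambda\le\Lambda_0$. Let $f_{\rm in}\ge0$ have finite mass and satisfy, for some $x_0>0$,
\begin{equation}\label{datum}
|f_{\rm in}(x)-F(x)|\le\Lambda_0x^{-1-\rho}\qquad\text{for }0<x\le x_0 .
\end{equation}
Then, for every $T>0$, there is a continuum of mass-conserving solutions with datum $f_{\rm in}$ which are pairwise different on $[0,T]$. All of them satisfy $M_p(f(t))\le M_p(f_{\rm in})<\infty$ for $\rho<p\le1$ and $t\ge0$.
\end{teo}

\begin{cor}\label{rational}
Let $\gamma<\rho<1$. There are a polynomial $P$, positive on $[0,\frac14]$, and a non-negative $f_{\rm in}\in C^\infty(0,\infty)$ with bounded support, bounded above and below by positive multiples of $x^{-1-\rho}$ near the origin, such that \eqref{smol} with
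\[
K(x,y)=(x+y)^\gamma P\Big(\frac{xy}{(x+y)^2}\Big)
\]
has a continuum of mass-conserving solutions with datum $f_{\rm in}$.
\end{cor}

\begin{rmk}
This kernel satisfies \eqref{FLclass}, and $M_p(f_{\rm in})<\infty$ for all $p>\rho$. If $\gamma<0$, we may take $\rho<0$, so that the number of clusters is finite as well. Condition \eqref{datum} concerns only a neighbourhood of the origin. Hence the data covered by Theorem \ref{main} are dense among the non-negative functions in $L^1(x\der x)$.
\end{rmk}

\begin{rmk}
The Brownian kernel corresponds to $\alpha=\beta=\frac13$. Thus it can be modified on a bounded set of size ratios so that uniqueness fails. We make no claim about the unmodified Brownian kernel.
\end{rmk}

\begin{teo}\label{longtime}
Let $\gamma=\alpha=0$, let $\rho\in(0,1)$, and let $K$ be a (bounded) kernel as in Theorem \ref{main}. There are two smooth integrable data, bounded by $Cx^{-1-\rho}$ and equal outside a compact subset of $(0,\infty)$, whose unique solutions $f,\tilde f\in C^1([0,\infty);L^1)$ satisfy, for some $\varphi\in C_c^\infty(0,\infty)$,
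\[
\limsup_{t\to\infty}\Big|\,t\int\varphi\big(xt^{-1/\rho}\big)\big(f-\tilde f\big)(t,x)\der x\Big|>0 .
\]
\end{teo}

\subsection*{The case of weakly singular data}

For $\gamma=0$, no single kernel in Corollary \ref{rational} can serve for all $\rho>0$.

\begin{teo}\label{unique}
Let $K\in C^1((0,\infty)^2)$ be symmetric, with $0<\kappa_0\le K\le\kappa_1$ and $x|\partial_xK|\le\kappa_2$. Assume that $M_1(f_{\rm in})+M_p(f_{\rm in})<\infty$ for some $p\in(0,\frac12]$ with $p<\kappa_0/(\kappa_0+4\kappa_2)$. Then there is at most one mass-conserving solution with datum $f_{\rm in}$.
\end{teo}

\section{The case of fast absorption}

Multiplying the kernel by $\Lambda$ only changes the unit of time. In this section we therefore take $K=K_0+\Lambda K_1$.

\subsection{Reduction to a transport equation and alternation of the levels}\label{transport}

The parameters are chosen in the order $Q,\delta,R,\Lambda_0$. We first fix $Q$ with
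\[
Q^{1/3}\ge100,\qquad q:=Q^{\rho-\gamma}\ge400 .
\]
Let $\delta\in(0,\frac1{10})$ be so small that $y^\gamma$ and $y^{1+\gamma}$ belong to $[0.9,1.1]$ for $y\in I:=[1,1+\delta]$. One more smallness condition is imposed in \eqref{delta}. Put $\eta:=25\delta$. We take $g\in C_c^\infty((1,1+\delta))$ with $g\ge0$ and $\int g=1$, and smooth functions $k_1,k_2$ with values in $[0,1]$ such that
\begin{align*}
&k_1=1\text{ on }[\tfrac12,2], &&\supp k_1\subset[\tfrac13,3],\\
&k_2=1\text{ on }[1+3\delta,2], &&\supp k_2\subset[1+2\delta,3].
\end{align*}
Let $R=Q^{m+1/3}$, where the integer $m$ is large; in particular $\eta R^{1-\rho}\ge1$. We define
\begin{align}
K_0(x,y)=K_0(y,x)&:=\eta R\,y^\gamma\Big[k_1\Big(\frac{x}{Ry}\Big)+Q^{-\gamma}k_2\Big(\frac{Qx}{Ry}\Big)\Big]\qquad\text{for }y\le x,\label{K0}\\
F(x)&:=\sum_{n\in\mathbb Z}Q^{n(1+\rho)}\Big[g(Q^nx)+\frac1{\eta R^2}\,g\Big(\frac{Q^nx}R\Big)\Big].\label{F}
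\end{align}
The kernel $K_0$ is homogeneous of degree $\gamma$. It vanishes near the diagonal, hence it is smooth, and
\begin{equation}\label{windows}
K_0(x,y)\ne0,\ y\le x\quad\Longrightarrow\quad x/y\in[R/Q,3R/Q]\cup[R/3,3R].
\end{equation}
The two terms in \eqref{F} are the droplets and the collectors of level $n$. Their numbers are $Q^{n\rho}$ and $Q^{n\rho}/(\eta R)$. The droplets lie in the set $\mathcal B:=\bigcup_{n\in\mathbb Z}Q^n\supp g$.

We pass from one level to the next with the scaling
\[
(\Sc f)(t,x):=Q^{-1-\rho}f(t/q,x/Q).
\]
It leaves $F$ invariant. It maps solutions for a kernel $\tilde K$ to solutions for $Q^\gamma\tilde K(\cdot/Q,\cdot/Q)$, and this operation leaves $K_0$ and $W$ invariant. It is therefore enough to study level $0$, for the following class of solutions. We write $\omega(x):=\min\{x^{1-\alpha},x^\beta\}$. By \eqref{exponents}, the function $\omega x^{-1-\rho}$ is integrable.

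\begin{defi}\label{admissible}
Let $\Lambda_0\in(0,1]$. Let $0\le f\in C^1([0,\infty);L^1)$ solve \eqref{smol} for a symmetric kernel $\tilde K\ge0$ which is bounded on $D\times D$, where $D$ is an interval carrying every $f(t)$. We call $f$ \emph{admissible of depth} $j\in\{0,1,2,\dots\}$ if
\begin{enumerate}
\item[(A1)] $K_0\le\tilde K\le K_0+\Lambda_0W$ whenever $\min\{x,y\}\le R^3$;
\item[(A2)] $\int\omega f(t)\der x\le1+\int\omega(F+x^{-1-\rho})\der x$ for all $t\ge0$;
\item[(A3)] $|f(0,x)-F(x)\one_{\{x\ge Q^{1/2-j}\}}|\le\Lambda_0x^{-1-\rho}$ for $x\le R^3$.
\end{enumerate}
\end{defi}

Thus the droplets of the levels $n\ge j$ have been removed. In this subsection, $C$ is independent of $R$, of $\Lambda_0$, and of the admissible solution and its depth. The constant $C_R$ may also depend on $R$. We write $o(1)$ for any quantity whose modulus is at most
\[
C\big(R^{\rho-1}+R^{\gamma-\rho}+R^{-1}\big)+C_R\Lambda_0 .
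\]
It can be made arbitrarily small by choosing first $R$ large and then $\Lambda_0$ small.

An admissible solution can be tested with any bounded measurable function. For $\varphi(x)=x\one_{\{x\le\theta\}}$ we have $\chi_\varphi\le-y\one_{\{y\le\theta<x+y\}}$. Hence, for $\theta\le R^3$ and $t\ge0$,
\begin{equation}\label{mass}
\int_0^\theta xf(t)\der x+\int_0^t\iint_{\{y<x,\ y\le\theta<x+y\}}yK_0f(s,x)f(s,y)\der x\der y\der s
\le\int_0^\theta xf(0)\der x\le C_0\theta^{1-\rho}.
\end{equation}
The last inequality follows from (A3) by summing geometric series. Since $\eta R^{1-\rho}\ge1$, the constant $C_0$ depends only on $Q$ and $\rho$.

We describe the collectors of level $0$ in the variable $z=x/R$. Their density and their velocity are
\begin{equation}\label{uv}
u(t,z):=\eta R^2f(t,Rz),\qquad
v(t,z):=\eta\int y^{1+\gamma}\Big[k_1\Big(\frac zy\Big)+Q^{-\gamma}k_2\Big(\frac{Qz}y\Big)\Big]f(t,y)\der y .
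\end{equation}
Note that $v(t,z)=R^{-1}\int_0^{Rz}yK_0(Rz,y)f(t,y)\der y$. For $z\in[\frac1{20},10]$ only $y\in[\frac1{60},10Q]$ contributes. For such $z$, \eqref{mass} gives $0\le v\le C_1\eta$, where $C_1$ depends only on $Q,\gamma,\rho$. It also gives $|\partial_zv|+|\partial_z^2v|\le C$. We now fix $\delta$ so small that
\begin{equation}\label{delta}
qC_1\eta\le\tfrac1{12}.
\end{equation}
We multiply $v$ by a fixed smooth cut-off with values in $[0,1]$, equal to one on $[\frac1{15},8]$ and supported in $[\frac1{20},10]$, and we keep the name $v$. Let $Z$ be its flow:
\[
\partial_tZ(t,z)=v(t,Z(t,z)),\qquad Z(0,z)=z.
\]
Then $Z$ is non-decreasing in $t$, and $Z(t,z)\in[1,2]$ for $z\in I$ and $t\le q$.

\begin{defi}
An admissible solution is \emph{active} if $Z(1,z)\ge1+5\delta$ for all $z\in I$. It is \emph{idle} if $Z(q,z)\le1+2\delta$ for all $z\in I$.
\end{defi}

We need three facts. The first says that few clusters are found away from $\mathcal B$.

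\begin{prop}\label{gaps}
Let $\varphi$ be a Lipschitz function with compact support in $(0,\infty)$, and let $\Sigma\subset(0,\infty)\setminus\mathcal B$ be compact, both independent of $R$. Let $R$ be large, let $f$ be admissible and let $\ell\in\{1,Q^m,Q^{2m}\}$. Then
\begin{align}
\int_0^q\iint_{\{y<x\}}K_0\Big|\varphi\Big(\frac{x+y}\ell\Big)-\varphi\Big(\frac x\ell\Big)\Big|f(t,x)f(t,y)\der x\der y\der t&\le CR^{\rho-1}\ell^{-\rho},\label{shift}\\
\sup_{t\le q}\int_{\ell\Sigma}f(t,x)\der x&\le CR^{\rho-1}\ell^{-\rho}+C_R\Lambda_0,\label{few}
\end{align}
with constants depending on $\varphi$ and $\Sigma$, respectively.
\end{prop}

\begin{prop}[Transport of the collectors]\label{dual}
Let $f$ be admissible and let $\varphi\in C^2$ be supported in $[\frac16,6]$. Then, for $t\le q$,
\[
\int\varphi(z)u(t,z)\der z=\int\varphi(Z(t,z))g(z)\der z+o(1)\|\varphi\|_{C^2}.
\]
\end{prop}

\begin{prop}[Alternation]\label{alternation}
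One can fix $R$ and then $\Lambda_0$ so that the following statements hold.
\begin{enumerate}
\item An admissible solution of depth $0$ is idle.
\item Let $f$ be admissible of depth $j\ge1$, and let $\Sc f$ be admissible. If $\Sc f$ is idle, then $f$ is active. If $\Sc f$ is active, then $f$ is idle.
\item The number $\mathcal O(f):=\eta R\int k_2(x/R)f(1,x)\der x$ is at least $\frac34$ if $f$ is active, and at most $\frac14$ if $f$ is idle.
\end{enumerate}
\end{prop}

Being active and being idle are exact inequalities. For this reason no errors accumulate when Statement 2 is iterated.

\begin{proof}[Proof of Proposition \ref{gaps}]
We first isolate the contribution of $K_0$. Let $\phi$ be Lipschitz and supported in $[a,a']\subset(0,\infty)$. For $y\le x$ we have $|\chi_\phi|\le2\|\phi'\|_\infty y$, and $\chi_\phi=0$ unless $x\ge a/2$ and $y\le a'$. Therefore
\begin{equation}\label{omega}
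W|\chi_\phi|\le C(a,a')\|\phi'\|_\infty\,\omega(x)\omega(y).
\end{equation}
If $a'\le R^3$, then (A1) and (A2) imply
\begin{equation}\label{K0form}
\Big|\int\phi\,\partial_tf\der x-\iint_{\{y<x\}}K_0\chi_\phi f(t,x)f(t,y)\der x\der y\Big|\le C(a,a',R)\|\phi'\|_\infty\Lambda_0 .
\end{equation}

Let $\supp\varphi\subset[1/L,L]$. The integrand in \eqref{shift} vanishes unless $x\le L\ell$ and $x+y\ge\ell/L$. By \eqref{windows} we may also assume $y\le\theta:=LQ\ell/R$. For large $R$ we have $\theta<\ell/L\le x+y$. The difference in \eqref{shift} is at most $Cy/\ell$, so \eqref{mass} bounds the integral by $C\theta^{1-\rho}/\ell$. This is \eqref{shift}.

For \eqref{few}, choose $\varphi\ge0$ equal to one on $\Sigma$ and to zero on $\mathcal B$. Since $\ell\mathcal B=\mathcal B$, only collectors contribute to $\int\varphi(x/\ell)F\der x$. They belong to a bounded number of levels, for which $RQ^{-n}$ is comparable to $\ell$. By (A3),
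\[
\int\varphi(x/\ell)f(0,x)\der x\le CR^{\rho-1}\ell^{-\rho}+C_R\Lambda_0 .
\]
We integrate \eqref{K0form} in time with $\phi=\varphi(\cdot/\ell)$, drop the term $-\phi(y)\le0$ in $\chi_\phi$, and use \eqref{shift}.
\end{proof}

In the next two proofs we use the rate at which a cluster of size $y$ is absorbed by larger ones,
\[
\lambda(t,y):=\int_y^\infty K_0(x,y)f(t,x)\der x .
\]

\begin{proof}[Proof of Proposition \ref{dual}]
Put $J:=[\frac1{13},6]$. The set $Q^{1/3}J$ does not meet $\mathcal B$. By \eqref{few} with $\ell=Q^m$, and for $\Lambda_0$ small in terms of $R$,
\begin{equation}\label{ubound}
\int_Ju(s,z)\der z\le C\qquad\text{for }s\le q .
\end{equation}
By \eqref{windows}, a cluster with size in $RJ$ can only be absorbed through $K_0$ by a cluster with size in $Q^{2m}\Sigma$, where
\[
\Sigma:=Q^{2/3}[\tfrac1{39},18]\cup Q^{-1/3}[\tfrac1{13},18].
\]
This set does not meet $\mathcal B$ either, because $Q^{1/3}\ge100$. Hence \eqref{few} with $\ell=Q^{2m}$ gives
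\begin{equation}\label{survive}
\lambda(s,Rz)\le CR^{1+\gamma}R^{\rho-1}R^{-2\rho}+C_R\Lambda_0=CR^{\gamma-\rho}+C_R\Lambda_0\qquad\text{for }z\in J,\ s\le q .
\end{equation}

Let $\psi$ solve the dual equation
\[
\partial_s\psi+v\,\partial_z\psi=0\quad\text{for }0\le s\le t,\qquad\psi(t,\cdot)=\varphi .
\]
It is constant along the characteristics. Thus $\psi(0,z)=\varphi(Z(t,z))$ and $\|\psi(s)\|_{C^2}\le C\|\varphi\|_{C^2}$. By \eqref{delta}, $\psi(s)$ is supported in $[\frac1{12},6]$. We apply \eqref{K0form} with $\phi(x)=\eta R\,\psi(s,x/R)$ and obtain
\[
\frac{\mathrm d}{\mathrm ds}\int\psi u\der z=\int u(s,z)\int_0^{Rz}K_0(Rz,y)\,r(s,z,y)f(s,y)\der y\der z-\int\psi\,\lambda(s,Rz)\,u\der z+o(1)\|\varphi\|_{C^2},
\]
where
\[
r(s,z,y):=\psi\Big(s,z+\frac yR\Big)-\psi(s,z)-\frac yR\,\partial_z\psi(s,z).
\]
On the support of the kernel we have $y\le Qz$. For large $R$, the remainder $r$ therefore contributes only for $z\in J$, and there $|r|\le CR^{-2}y\|\varphi\|_{C^2}$. The inner integral is then at most $CR^{-1}v(s,z)\|\varphi\|_{C^2}$ in modulus. By \eqref{ubound} and \eqref{survive}, the whole right-hand side is $o(1)\|\varphi\|_{C^2}$. Finally, $|u(0,z)-g(z)|\le C_R\Lambda_0$ on $J$ by (A3). Integration over $[0,t]$ gives the result.
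\end{proof}

\begin{proof}[Proof of Proposition \ref{alternation}]
Statement 3 is Proposition \ref{dual} with $\varphi=k_2$ and $t=1$. Indeed, for $z\in I$, the value $k_2(Z(1,z))$ is one in the active case and zero in the idle case.

For the other statements, take a smooth $\zeta$ with values in $[0,1]$, equal to one on $I$ and supported in $[\frac12,2]$. We follow the number of droplets
\[
b(t):=\int\zeta(y)f(t,y)\der y .
\]
By (A3), $b(0)=o(1)$ if the depth is $0$, and $b(0)=1+o(1)$ otherwise.

\textbf{Step 1.} We relate $b$ to the flow. The compact set $\Sigma_0:=[\frac13,1]\cup[1+\delta,4]\cup[\frac Q3,Q]$ does not meet $\mathcal B$. By \eqref{few} with $\ell=1$, for $t\le q$,
\begin{equation}\label{junk}
\int_{\Sigma_0}f(t)\der y=o(1),\qquad b(t)=\int_If(t)\der y+o(1).
\end{equation}
For $z\in[1,2]$ and $y\in I$ we have $k_1(z/y)=1$. For $z\in[1,1+2\delta]$, the first term of $v$ in \eqref{uv} involves only $y\in[\frac13,4]$, and the second only $y\in[\frac Q3,Q]$. Therefore
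\begin{align*}
v(t,z)&\ge\tfrac12\eta\,b(t)-o(1)&&\text{for }z\in[1,2],\\
v(t,z)&\le2\eta\,b(t)+o(1)&&\text{for }z\in[1,1+2\delta].
\end{align*}
We deduce two criteria:
\begin{equation}\label{criteria}
\int_0^1b\der t\ge0.42\ \Longrightarrow\ f\text{ is active},\qquad\quad
\int_0^qb\der t\le\frac5q\ \Longrightarrow\ f\text{ is idle}.
\end{equation}
In the first case, a characteristic starting in $I$ has moved by at least $0.21\eta-o(1)\ge5\delta$ at time $1$. In the second case, as long as $t\le q$ and it remains in $[1,1+2\delta]$, it has moved by at most $10\eta/q+o(1)\le\frac58\delta+o(1)<\delta$. So it does not reach $1+2\delta$.

\textbf{Step 2.} By \eqref{K0form} and \eqref{shift} with $\ell=1$,
\begin{equation}\label{b}
b'(t)=-\int\zeta(y)\lambda(t,y)f(t,y)\der y+e(t),\qquad\int_0^q|e|\der t=o(1).
\end{equation}
In particular,
\begin{equation}\label{monotone}
b(t)\le b(s)+o(1)\qquad\text{for }0\le s\le t\le q .
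\end{equation}
If the depth is $0$, then $b=o(1)$ on $[0,q]$, and \eqref{criteria} proves Statement 1.

Assume now the hypotheses of Statement 2. Let $\hat u$ and $\hat Z$ be the collector density and the flow of $\Sc f$. A change of variables in \eqref{K0} gives, for $y\in[\frac12,2]$,
\[
\lambda(t,y)=y^\gamma\int k_1\Big(\frac zy\Big)u(t,z)\der z+q\,y^\gamma\int k_2\Big(\frac zy\Big)\hat u(qt,z)\der z .
\]
The functions $k_i(\cdot/y)$ are supported in $[\frac16,6]$ and are uniformly bounded in $C^2$. For $t\le1$ we may apply Proposition \ref{dual} to both $f$ and $\Sc f$. We find that $\lambda(t,y)\le C$ on $[\frac12,2]$ and that
\begin{equation}\label{rate}
\lambda(t,y)=y^\gamma\Big[1+q\int k_2\Big(\frac{\hat Z(qt,z)}y\Big)g(z)\der z\Big]+o(1)\qquad\text{for }y\in I,\ t\le1 .
\end{equation}
By \eqref{junk}, the sizes $y\notin I$ contribute $o(1)$ to the integral in \eqref{b} when $t\le1$.

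\textbf{Step 3.} Let $\Sc f$ be idle. Then the integral in \eqref{rate} vanishes, so $\lambda\le2$ on $I$. From \eqref{b} we obtain $b(t)\ge e^{-2t}-o(1)$ on $[0,1]$. Since $\frac12(1-e^{-2})>0.43$, the solution $f$ is active by \eqref{criteria}.

\textbf{Step 4.} Let $\Sc f$ be active. For $t\in[\frac1q,1]$ and $y,z\in I$ we have
\[
1+3\delta\le\frac{1+5\delta}{1+\delta}\le\frac{\hat Z(qt,z)}y\le2 .
\]
The integral in \eqref{rate} then equals one, so $\lambda\ge q/2$ on $I$. By \eqref{junk}, \eqref{b} and \eqref{monotone}, we get $b(t)\le e^{-(qt-1)/2}+o(1)$ on $[\frac1q,1]$. Using \eqref{monotone} on $[0,\frac1q]$ and on $[1,q]$, we conclude that
\[
\int_0^qb\der t\le\frac1q+\frac2q+qe^{-(q-1)/2}+o(1)\le\frac5q .
\]
Hence $f$ is idle.

We have imposed finitely many smallness conditions on terms $o(1)$, and none of them depends on the solution or on its depth. They all hold if $R$ is large and then $\Lambda_0$ is small.
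\end{proof}

\subsection{Limits of truncated solutions and non-uniqueness}\label{limit}

From now on $R$ and $\Lambda_0$ are as in Proposition \ref{alternation}. Let $K_1$, $\Lambda$ and $f_{\rm in}$ be as in Theorem \ref{main}. Constants may now depend on $K$ and $f_{\rm in}$, but not on the truncation parameter $\epsilon$. Note that $K+x|\partial_xK|\le CW$.

Let $\xi:[0,\infty)\to[0,1]$ be continuous, with $\xi=1$ on $[0,1]$ and $\xi=0$ on $[2,\infty)$. For $\epsilon\in(0,1)$ we consider \eqref{smol} with
\[
K^\epsilon(x,y):=K(x,y)\xi(\epsilon(x+y)),\qquad f^\epsilon(0):=f_{\rm in}\one_{[\epsilon,1/\epsilon]} .
\]
This is an equation with a bounded kernel on $[\epsilon,2/\epsilon]$. By the Picard theorem and the decay of $M_0$, it has a unique global solution $0\le f^\epsilon\in C^1([0,\infty);L^1)$ carried by this interval. The solution conserves mass. By Gr\"onwall's lemma, $\epsilon\mapsto f^\epsilon(t)$ is continuous from $(0,1)$ to $L^1$. Since $\chi_\varphi\le0$ for $\varphi=x^p$ with $p\le1$, we have
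\begin{equation}\label{moments}
M_p(f^\epsilon(t))\le M_p(f_{\rm in})<\infty\qquad\text{for }\rho<p\le1 .
\end{equation}

\begin{prop}\label{compact}
Every sequence $\epsilon\to0$ has a subsequence along which $xf^\epsilon(t)\rightharpoonup xf(t)$ weakly in $L^1$ for all $t\ge0$, where $f$ is a mass-conserving solution with datum $f_{\rm in}$.
\end{prop}

\begin{proof}
We use the weak compactness method of Stewart \cite{Ste}. Put $\mu^\epsilon:=xf^\epsilon$.

\textbf{Step 1.} We control the large sizes. For $\varphi=(x-L)_+$ and $y\le x$ we have $\chi_\varphi\le y\one_{\{x>L/2\}}$, and thus $K\chi_\varphi\le CL^{\beta-1}xy^{1-\alpha}$. By \eqref{moments},
\[
\int(x-L)_+f^\epsilon(t)\der x\le\int(x-L)_+f_{\rm in}\der x+CtL^{\beta-1}.
\]
Hence $\int_{2L}^\infty\mu^\epsilon(t)\der x\to0$ as $L\to\infty$, uniformly in $\epsilon$ and for bounded $t$.

\textbf{Step 2.} We prove uniform integrability. The function $\mu^\epsilon$ solves $\partial_t\mu^\epsilon=\mathcal A\mu^\epsilon$, where
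\[
\mathcal Aw(x):=\int_0^xK^\epsilon(x-y,y)f^\epsilon(t,y)w(x-y)\der y-w(x)\int K^\epsilon(x,y)f^\epsilon(t,y)\der y .
\]
Let $0<\ell<L$, $2L\epsilon\le1$ and $N>0$. For $x\in[\ell,L]$, the bound on $\partial_xK$ and \eqref{moments} give
\[
\int_0^{x-\ell}|K(x-y,y)-K(x,y)|f^\epsilon(t,y)\der y\le C(\ell,L)M_{1-\alpha}(f_{\rm in})=:c .
\]
So $H:=Ne^{ct}\one_{\{x\ge\ell\}}$ satisfies $\partial_tH\ge\mathcal AH$ on $(0,L)$. For $w=\mu^\epsilon-H$ we obtain
\[
\frac{\mathrm d}{\mathrm dt}\int_0^Lw_+\der x\le\int_0^L\mathcal A(w_+)\der x\le0 .
\]
It follows that
\[
\int_0^L\big(\mu^\epsilon(t)-Ne^{ct}\big)_+\der x\le\int_0^\ell xf_{\rm in}\der x+\int(xf_{\rm in}-N)_+\der x .
\]
The right-hand side is small if $\ell$ is small and $N$ is large.

\textbf{Step 3.} We pass to the limit. Let $\varphi\in C_c^1(0,\infty)$. By \eqref{omega} we have $K|\chi_\varphi|\le C\omega(x)\omega(y)$. Hence $\int\varphi f^\epsilon(t)\der x$ is Lipschitz in $t$, uniformly in $\epsilon$. By Steps 1 and 2 and the theorems of Dunford--Pettis and Arzel\`a--Ascoli, a subsequence of $\mu^\epsilon(t)$ converges weakly in $L^1$ for every $t$. The limit $xf(t)$ is weakly continuous in time and has integral $M_1(f_{\rm in})$.

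The part of the collision integral in \eqref{weakform} over $[1/L,L]^2$ converges by weak convergence. The remaining part is uniformly small for large $L$. This follows from \eqref{moments}, because $\omega(x)/x\to0$ at infinity and $\omega(x)/x^p\to0$ at the origin for $\rho<p<1-\alpha$. Thus $f$ satisfies \eqref{weakform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T>0$. Since $\beta<\rho$, we can fix an integer $n_0\ge1$ such that
\[
q^{-n_0}\le T,\qquad Q^{n_0}\ge4R^4,\qquad Q^{-n_0}R^3\le x_0,\qquad Q^{n_0(\beta-\rho)}\int_{x_0}^\infty x^\beta f_{\rm in}\der x\le1 .
\]
Let $\epsilon_N:=Q^{1/2-N}$. We claim that $\Sc^nf^{\epsilon_N}$ is admissible of depth $N-n$ whenever $n_0\le n\le N$.

The upper bound in (A1) follows from \eqref{K1}. If $\min\{x,y\}\le R^3$ and $K_0(x,y)\ne0$, then $x+y\le4R^4\le Q^n$, so the rescaled cut-off $\xi(\epsilon_NQ^{-n}(x+y))$ equals one. This gives the lower bound. Since $\chi_\omega\le0$, it suffices to check (A2) at $t=0$. There it follows from \eqref{datum} and from the last condition on $n_0$. Finally, (A3) is a rescaled form of \eqref{datum}.

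By Proposition \ref{alternation} and induction from $n=N$ down to $n=n_0$, the solution $\Sc^{n_0}f^{\epsilon_N}$ is idle if $N-n_0$ is even and active if $N-n_0$ is odd. The function $\epsilon\mapsto\mathcal O(\Sc^{n_0}f^\epsilon)$ is continuous. At the points $\epsilon_N$ it is alternately at most $\frac14$ and at least $\frac34$. Therefore every value $\sigma\in[\frac14,\frac34]$ is attained along a sequence $\epsilon\to0$.

The number $\mathcal O(\Sc^{n_0}f)$ is the integral of $f(q^{-n_0})$ against a fixed function in $C_c^\infty(0,\infty)$. Hence Proposition \ref{compact} yields a mass-conserving solution $f_\sigma$ with datum $f_{\rm in}$ and
\[
\mathcal O(\Sc^{n_0}f_\sigma)=\sigma .
\]
These solutions are pairwise different at the time $q^{-n_0}\le T$. The moment bounds follow from \eqref{moments}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
Take $\alpha=0$ and write $s=xy/(x+y)^2$. By symmetry and homogeneity, $K_0=(x+y)^\gamma h(s)$, where $h$ is continuous on $[0,\frac14]$. By the Weierstrass theorem there is a polynomial $P$ with $\frac14\Lambda_0\le P-h\le\frac12\Lambda_0$ on this interval. Since $(x+y)^\gamma\le2W$, the kernel
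\[
K_1:=\Lambda_0^{-1}\big[(x+y)^\gamma P(s)-K_0\big]
\]
satisfies \eqref{K1}, and $K_0+\Lambda_0K_1=(x+y)^\gamma P(s)$. We apply Theorem \ref{main} to the datum $F+\Lambda_0x^{-1-\rho}$, cut off smoothly at large sizes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{longtime}]
Let $f$ and $\tilde f$ have the data $F\one_{\{x\ge Q^{1/2}\}}$ and $F\one_{\{x\ge Q^{-1/2}\}}$. These are integrable, and they are smooth because $F$ vanishes near $Q^{\pm1/2}$. The function $\omega=\min\{x,1\}$ is now bounded and $\chi_\omega\le0$. Hence, for every $n\ge0$, the solution $\Sc^{-n}f$ is admissible of depth $n$, and so is $\Sc^{1-n}\tilde f$. By Proposition \ref{alternation}, one of $\Sc^{-n}f$ and $\Sc^{-n}\tilde f$ is active and the other one is idle. With $t_n:=q^n=Q^{n\rho}$, Statement 3 of that proposition gives
\[
\Big|\,\eta R\,t_n\int k_2\Big(\frac{x}{Rt_n^{1/\rho}}\Big)(f-\tilde f)(t_n,x)\der x\Big|\ge\frac12\qquad\text{for all }n\ge0 .
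\]
Returning to the original unit of time only rescales the test function.
\end{proof}

\section{The case of weakly singular data}\label{weak}

We compare two solutions through their tail distributions, as in \cite{FL}. The resulting Gr\"onwall coefficient is of order $1/t$, which is not integrable. We compensate for this by showing that the distance vanishes to high order at $t=0$. Constants may depend on $K$, $p$ and $f_{\rm in}$.

\begin{proof}[Proof of Theorem \ref{unique}]
\textbf{Step 1.} Let $f$ be a mass-conserving solution. For $s>0$ put $\varphi_s:=1-e^{-sx}$ and $h:=sx-\varphi_s$. Take cut-offs $\zeta_j\in C_c^\infty(0,\infty)$, equal to one on $[1/j,j]$, with $|x^k\zeta_j^{(k)}|\le C$ for $k\le2$. For fixed $s$ the functions $(h\zeta_j)''$ are uniformly bounded, so $|\chi_{h\zeta_j}|$ is bounded by a multiple of $xy$. By dominated convergence, \eqref{weakform} holds for $h$. By conservation of mass it then holds for $\varphi_s$.

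Since $\chi_{\varphi_s}=-\varphi_s(x)\varphi_s(y)$, the function $B(t):=\int\varphi_sf(t)\der x$ satisfies $B'\le-\frac12\kappa_0B^2$. Thus $B(t)\le2/(\kappa_0t)$ and $B(t)\le B(0)$. We let $s\to\infty$ in the first bound and integrate the second against $s^{-1-p}\der s$. This gives
\begin{equation}\label{number}
M_0(f(t))\le\frac2{\kappa_0t},\qquad M_p(f(t))\le M_p(f_{\rm in}).
\end{equation}
As $K$ is bounded, it follows from \eqref{smol} that $f\in C^1((0,\infty);L^1((1+x)\der x))$.

\textbf{Step 2.} Let $\tilde f$ be a second solution with the same datum, and set
\[
E(t,x):=\int_x^\infty(f-\tilde f)(t,y)\der y,\qquad D(t):=\int|E(t,x)|\der x .
\]
As $t\to0$, the tail distributions of $f$ and $\tilde f$ converge pointwise to that of $f_{\rm in}$. All of them have integral $M_1(f_{\rm in})$. By Scheff\'e's lemma, $D(t)\to0$.

Let $\psi(x):=\int_0^x\operatorname{sgn}E(t,y)\der y$. For almost every $t>0$,
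\begin{align*}
D'(t)&=\frac12\iint K\chi_\psi\,(f-\tilde f)(t,x)\,(f+\tilde f)(t,y)\der x\der y\\
&=\frac12\iint E(t,x)\,\partial_x[K\chi_\psi]\,(f+\tilde f)(t,y)\der x\der y .
\end{align*}
The second equality holds because $x\mapsto K\chi_\psi$ is Lipschitz and vanishes at $x=0$. We have $E(t,x)[\psi'(x+y)-\psi'(x)]\le0$ and $|\chi_\psi|\le2\min\{x,y\}$. With $A:=4\kappa_2/\kappa_0$, we deduce from \eqref{number} that
\begin{equation}\label{D}
\begin{aligned}
D'(t)&\le\kappa_2\iint|E(t,x)|\min\Big\{1,\frac yx\Big\}(f+\tilde f)(t,y)\der y\der x\\
&\le\int|E(t,x)|\min\Big\{\frac At,C_2x^{-p}\Big\}\der x
\end{aligned}
\end{equation}
for some constant $C_2>0$.

\textbf{Step 3.} We use \eqref{D} three times. First, $p\le1-p\le1$, so the moments of order $1-p$ are bounded. Hence $\int|E|x^{-p}\der x\le C$, and $D(t)\le Ct$.

Next, we split the last integral in \eqref{D} at $x=(2C_2t)^{1/p}$ and use $|E|\le Cx^{-p}$ below this point. We obtain
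\[
D'(t)\le\frac{D(t)}{2t}+Ct^{1/p-2}.
\]
Since $t^{-1/2}D(t)\to0$ as $t\to0$, this implies $D(t)\le Ct^{1/p-1}$.

Finally, $t^{-A}D(t)$ is non-increasing by \eqref{D}. The assumption on $p$ means that $1/p-1>A$, so this function tends to zero as $t\to0$. Therefore $D\equiv0$ and $f=\tilde f$.
\end{proof}

\end{document}
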